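\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\OS}{\mathcal{O}_{\mathcal S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\pf}{\noindent{\bf Proof\,:} }
\newcommand{\eop}{\hfill$\Box$\bigskip}

\newtheorem{theorem}{Theorem}[section]
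\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remarks}[theorem]{Remarks}

\title{\bf Radiation Reaction of Relativistic Solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We consider charged solitons of the nonlinear Klein--Gordon--Maxwell
equations in an external potential $a(\eps t,\eps x)$, with the coupling fixed
and $\eps$ small. To lowest order they move according to the Lorentz force.
Radiation reaction and the retarded forces between different solitons are
corrections of order $\eps$. We prove that, for times of order $\eps^{-1}$, any
finite number of stable solitons follow the covariant Lorentz--Dirac equations,
with an error $\cO(\eps^2)$ in their macroscopic positions and velocities. The
mass in these equations is the total rest energy of the soliton, and the
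velocities may be relativistic. In particular, a free soliton which is hit by an
electromagnetic pulse obeys the Landau--Lifshitz equation. A perturbation of the
data of energy norm $o(\sqrt\eps)$ affects the motion at order $\eps$ only
through the charge and four-momentum which it adds.
\end{abstract}

\section{Introduction}

The equation of motion which Dirac \cite{Di} proposed in 1938 for a radiating
point charge is Lorentz covariant. The models in which radiation reaction has
been extracted from a Cauchy problem are not, since they describe the charge as a
rigid body. In this paper the charge is a soliton of a Poincar\'e invariant field
theory. It is held together by its own dynamics and it deforms when pushed. We
prove that it obeys Dirac's equation, with an error which is smaller than the
radiation reaction by one full order.

The theory consists of a complex scalar field $\phi$ and an electromagnetic
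potential $A_\mu$ on Minkowski space, signature $(-,+,+,+)$, governed by
\begin{equation}\label{system}
 D^\mu D_\mu\phi=U'(\phi),\qquad \partial^\mu F_{\mu\nu}=-J_\nu,\qquad
 J_\nu=\la i\phi,D_\nu\phi\ra .
\end{equation}
Here $F_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu$,
$\la z,z'\ra={\rm Re}\,\bar zz'$, and
\[ D_\mu=\partial_\mu-iA_\mu(t,x)-ia_\mu(\eps t,\eps x). \]
The coupling constant has been scaled into the self-interaction
$U(\phi)=\frac12\int_0^{|\phi|^2}W(z)\,dz$, for which $U'(\phi)=W(|\phi|^2)\phi$.
We assume
\begin{equation}\tag{$U$}
 W\in C^\infty[0,\infty),\quad W(0)=1,\quad W \mbox{ affine for large } z,\quad
 U(\phi)\ge c|\phi|^2 \mbox{ with } c>0 .
\end{equation}
The external potential $a=(a_0,\mathbf a)$ is a given function of the macroscopic
variables $(s,X)=(\eps t,\eps x)$. Its field in these variables is $f=da$, and we
require that
\begin{equation}\tag{$E$}
 a\in C^\infty(\R^4,\R^4)\mbox{ is bounded with all derivatives},\qquad
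 \dv\mathbf a=0 .
\end{equation}
On a compact set every smooth electromagnetic field has such a potential. If $f$
is a free wave, then $a$ can be counted as a part of $A$, and nothing in
(\ref{system}) is prescribed from outside. The stress-energy tensor is
\begin{equation}\label{stress}
 T_{\mu\nu}=\la D_\mu\phi,D_\nu\phi\ra+F_{\mu\kappa}F_\nu{}^\kappa
 -\eta_{\mu\nu}\big(\tfrac12\la D^\kappa\phi,D_\kappa\phi\ra+U(\phi)
 +\tfrac14F_{\kappa\lambda}F^{\kappa\lambda}\big).
\end{equation}

For $a=0$ the role of particles is played by the solutions
$\phi=R(x)e^{-i\omega t}$, $A_\mu=(-\alpha(x),0)$, known as gauged $Q$-balls
\cite{LSWW}. With $\Omega=\omega-\alpha$ they satisfy
\begin{equation}\label{soliton}
 -\Delta R+W(R^2)R=\Omega^2R,\qquad -\Delta\alpha=\Omega R^2 .
\end{equation}
We speak of a {\it soliton} if $0<|\omega|<1$, if $R$ is a positive radial
Schwartz function, and if $\alpha$ is radial and vanishes at infinity. Its charge
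is $Q=\int\Omega R^2$ and its mass is $M=\int T^{00}$. Note that
$\omega Q=\int(|\nabla\alpha|^2+\Omega^2R^2)>0$. For $|v|<1$ let
$\gamma=(1-v^2)^{-1/2}$ and $u^\mu=\gamma(1,v)$. Let $\hat y$ be the vector $y$
with its component along $v$ multiplied by $\gamma$, and set $R_v(y)=R(\hat y)$,
likewise $\alpha_v$ and $\Omega_v$. The soliton with velocity $v$ is
\begin{equation}\label{moving}
 \phi=R_v(x-vt)\,e^{i\omega u_\mu x^\mu},\qquad A_\mu=u_\mu\,\alpha_v(x-vt).
\end{equation}

On the macroscopic scale a soliton has diameter $\cO(\eps)$ and traces out a
world line $s\mapsto(s,q(s))$. Suppose there are $N$ of them, with
four-velocities $u_k$. Denoting by a prime the derivative with respect to proper
time, the electrodynamics of point charges predicts
\begin{equation}\label{LD}
 M_ku_k'=Q_k\Big(f+\eps\sum_{l\ne k}F_l^{\rm ret}\Big)u_k
 +\eps\,\frac{Q_k^2}{6\pi}\big(u_k''-(u_k')^2u_k\big).
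\end{equation}
Here $(fu)^\mu=f^{\mu\nu}u_\nu$, and $F_l^{\rm ret}=dA_l^{\rm ret}$ is the
retarded Li\'enard--Wiechert field of a charge $Q_l$ on the $l$-th world line.
These are the Lorentz--Dirac equations. They are of third order and have run-away
solutions. For $N=1$, inserting the Lorentz force into the last term gives the
second order equation of Landau and Lifshitz \cite{LL},
\begin{equation}\label{LLeq}
 Mu'=Qfu+\eps\,\frac{Q^2}{6\pi}\Big[\frac QM\,f'u
 +\frac{Q^2}{M^2}\big(f^2u-(fu)^2u\big)\Big].
\end{equation}
The problem is to show that solutions of the field equations behave in this way.

For a rigid and weakly charged body the motion to lowest order was obtained in
\cite{KKS}. Kunze and Spohn treated the next order, for a scalar field in
\cite{KS1} and for the Maxwell field in \cite{KS2}. They showed that the physical
solutions of the third order equation form a center manifold, and that the true
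motion stays close to one of them. Their error is $\cO(\eps^2)$ for the energy,
but for the position it is $\cO(\eps)$, which is the size of the radiation
reaction itself. Moreover, rigidity singles out a frame, so that the effective
equation is not (\ref{LD}). A sharper comparison and a fully relativistic theory
are the two loose ends named in the introduction to the first version of
\cite{Sp}. A covariant model with a prescribed charge distribution is developed
in \cite{AK}.

Gralla, Harte, and Wald \cite{GHW} derived the covariant self-force in the
scaling used here. They start from the assumption that there is a family of exact
solutions whose rescaled current and stress-energy depend smoothly on $\eps$. The
existence and the stability of such families are not part of their analysis. Long
and Stuart \cite{LS} proposed (\ref{system}) as a well-posed relativistic model
for the problem. They proved the Lorentz force law for one soliton, in a limit
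where the coupling tends to zero together with $\eps$, and left open whether the
next order gives (\ref{LLeq}). We establish (\ref{LD}) and (\ref{LLeq}) at fixed
coupling. To our knowledge this is the first derivation of the Lorentz--Dirac
equation from the Cauchy problem of a Poincar\'e invariant theory.

The proof has two parts. First we construct an approximate solution. Following
Dirac, we split the retarded self-field into a time-symmetric and a radiative
part, and treat the second as an external field. That the first part should only
contribute to the inertia is a familiar idea, see \cite{Di,Ha}. In our setting it
means that the equations for the deformation of the soliton must be solvable at
orders $\eps$ and $\eps^2$. The first condition turns out to be (\ref{LD}), and
the second holds by a reflection symmetry. Then we prove that the true solution
follows the approximate one. A bound on the distance to the soliton manifold
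would be too coarse, because the radiation alone has energy norm of order
$\sqrt\eps$. Instead we expand a localized energy around the approximate
solution, radiation included, and subtract the linear term. This combines the
relative energy of Dafermos \cite{Da} with the Lyapunov functions and the
modulation arguments of \cite{GSS,FGJS,St,MMT}. No dispersive estimate enters the
comparison, and hence neither a small charge nor a condition on the internal
modes of the soliton.

\section{Main results}

We write $\sigma=J^0$, $E_i=F_{i0}$, $B=\curl\bA$, $\Pi=D_0\phi$, and use bold
letters for spatial parts. A state is a point $\Psi=(\phi,\Pi,\bA,E)$ of the
energy space
\[ \cX=H^1\times L^2\times\dot H^1\times L^2, \]
with norm $\|\cdot\|$, where $\dot H^1=\{g\in L^6:\nabla g\in L^2\}$. Let
$\cX^1=\{\Psi\in\cX:\nabla\Psi\in\cX\}$. Then (\ref{system}) reads
\begin{equation}\label{flow}
 \dot\Psi=\mathbb X(\Psi)+\Gamma_{A_0}\Psi,\qquad \cG(\Psi):=\sigma-\dv E=0,
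\end{equation}
with
\begin{align*}
 \mathbb X(\Psi)&=\big(\Pi+ia_0\phi,\ \bD^2\phi-U'(\phi)+ia_0\Pi,\ -E,\
 \curl B-\bJ\big),\\
 \Gamma_g\Psi&=(ig\phi,\ ig\Pi,\ \nabla g,\ 0).
\end{align*}
By a solution we mean $\Psi\in C(\R,\cX^1)\cap C^1(\R,\cX)$ together with
$A_0\in C(\R,\dot H^1\cap\dot H^2)$. Under $(U)$ and $(E)$, every datum in
$\cX^1$ with $\cG=0$ and $\dv\bA=0$ has a unique global solution in the Coulomb
gauge, \cite[Prop.~1]{LS}. The condition $\dv\bA=0$ on the datum is removed by a
time-independent gauge transformation.

Given a soliton, let $H=-\Delta+R^2$, which is an isomorphism from $\dot H^1$ to
its dual. On real functions we define
\begin{align*}
 L&=-\Delta+W(R^2)+2R^2W'(R^2)-\Omega^2+4\,\Omega R\,H^{-1}\Omega R,\\
 \cQ(\eta)&=(\eta,L\eta)+\frac4{\omega Q}(\Omega^2R,\eta)^2,
\end{align*}
where $(\cdot,\cdot)$ is the scalar product of $L^2$. The soliton is called
{\it stable} if
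\begin{equation}\tag{$S$}
 \ker L={\rm span}\{\partial_1R,\partial_2R,\partial_3R\}\quad\mbox{and}\quad
 \cQ(\eta)>0\ \mbox{ for }\eta\in H^1\setminus\ker L .
\end{equation}
The form $\cQ$ is the second variation, with respect to $|\phi|$, of the energy
at fixed charge. Thus $(S)$ is the usual requirement of a nondegenerate local
minimum. It refers to the soliton at rest only, and it can be met.

\begin{proposition}\label{example}
Let $W_1>0$ be smooth, equal to $1-z+z^2$ for $z\le2$, and constant for $z\ge3$.
There are $\omega\in(0,1)$ and ${\sf e}_0>0$ such that, for every coupling
$0<{\sf e}\le{\sf e}_0$, the nonlinearity $W(z)=W_1(z/{\sf e}^2)$ satisfies $(U)$
and has stable solitons with the frequencies $\omega$ and $-\omega$.
\end{proposition}

Next we specify the comparison dynamics. Fix $\tau>0$ and $N$ stable solitons,
not necessarily equal. A family of smooth curves $q_k=q_k^\eps:\R\to\R^3$,
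$0<\eps\le\eps_0$, with velocities $v_k=dq_k/ds$, is called {\it admissible} if,
uniformly in $\eps$,
\begin{itemize}
\item[(a)] $|v_k|\le\bar v<1$, every derivative of $v_k$ is bounded, and $v_k$ is
constant for $s\le-1$;
\item[(b)] $|q_k(s)-q_l(s)|\ge10d$ for $k\ne l$ and $-1\le s\le\tau$, with some
$d>0$;
\item[(c)] the two sides of (\ref{LD}) differ by $\cO(\eps^2)$ in $C^1[0,\tau]$.
\end{itemize}
Condition (a) excludes the run-away solutions and takes the place of the center
manifold of \cite{KS1}. For $s<0$ no equation is imposed. This part of the world
lines determines the radiation which is present initially.

In Section \ref{approx-sect} we associate to an admissible family the states
$\Psi^\eps(t)$. They consist of $N$ solitons at the positions
$\eps^{-1}q_k(\eps t)$, deformed by localized terms of order $\eps$ and $\eps^2$,
together with the retarded field which they have produced.

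\begin{theorem}\label{mainthm}
Assume $(U)$ and $(E)$. Let $N$ stable solitons, a time $\tau>0$, and an
admissible family be given. Then there are $\eps_1,\delta_1,C>0$ such that the
following holds for $\eps\le\eps_1$.

{\rm (i)} There are data in $\cX^1$ with $\cG=0$ at distance at most
$C\eps^{5/2}$ from $\Psi^\eps(0)$.

{\rm (ii)} Let $\Psi$ be any solution of (\ref{flow}) with
$\delta:=\|\Psi(0)-\Psi^\eps(0)\|\le\delta_1$. Then there are $C^1$-curves
$x_k(t)$ such that, for $0\le s=\eps t\le\tau$,
\begin{gather}
 \Big\|\,|\phi(t,\cdot)|-\sum_kR_{k,v_k(s)}(\cdot-x_k(t))\Big\|_{L^2}
 \le C(\eps+\delta),\label{shape}\\
 |\eps x_k(t)-q_k(s)|+|\dot x_k(t)-v_k(s)|\le C(\eps^2+\delta).\label{track}
\end{gather}
Moreover, for every $h\in C^2_b(\R^3)$,
\begin{equation}\label{current}
 \Big|\int d^3x\,h(\eps x)J^\mu(t,x)-\sum_kQ_k\,h(q_k(s))\,(1,v_k(s))^\mu\Big|
 \le C(\eps^2+\delta)\|h\|_{C^2}.
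\end{equation}
\end{theorem}

The bound (\ref{current}) involves no choice of gauge or center. For a single
soliton which enters the field from outside, the data need no preparation.

\begin{cor}\label{pulse}
Assume $(U)$ and $(E)$, let $|v^0|<1$, and let $a$ vanish in a neighborhood of
the half-line $\{(s,sv^0):s\le0\}$. Let $\Psi$ be a solution with the initial
data of the stable soliton (\ref{moving}), $v=v^0$. Let $q$ solve the
Landau--Lifshitz equation (\ref{LLeq}) with $q(0)=0$, $v(0)=v^0$. Then for every
$\tau>0$ and all small $\eps$ the bounds (\ref{shape})--(\ref{current}) hold with
$\delta=0$.
\end{cor}

Theorem \ref{mainthm} resolves the radiation reaction if $\delta=o(\eps)$. Much
larger perturbations are allowed. Let $\chi$ be a smooth radial function with
$0\le\chi\le1$, equal to $1$ on the unit ball and supported in the ball of radius
$2$, and put $\chi_k(s,X)=\chi((X-q_k(s))/2d)$. The initial excess of charge and
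four-momentum is
\[ \delta_0=\sum_k\ \sum_{\Sigma\in\{J^0,T^{00},\dots,T^{03}\}}
 \Big|\int d^3x\,\chi_k(0,\eps x)\,
 \big[\Sigma(\Psi(0))-\Sigma(\Psi^\eps(0))\big]\Big| . \]

\begin{theorem}\label{robust}
In the setting of Theorem \ref{mainthm}(ii), for $0\le s=\eps t\le\tau$,
\[ |\eps x_k(t)-q_k(s)|\le C\big(\eps^2+\delta^2+\delta\sqrt\eps+\delta_0\big). \]
For $\mu=0$ the same bound may replace $C(\eps^2+\delta)$ in (\ref{current}).
\end{theorem}

\begin{remarks}{\rm
(i) Admissible families exist for all initial positions and velocities for which
the solutions $q_k^{(0)}$ of the Lorentz force equation do not collide in
$[0,\tau]$. Extend these curves so that (a) and (b) hold, and set
$q_k=q_k^{(0)}+\eps q_k^{(1)}$. The terms of order $\eps$ in (\ref{LD}) are a
linear second order equation for $q_k^{(1)}$ on $[0,\tau]$. Solve it with zero
data and extend the solution smoothly, with support in $[-1,\tau+1]$.
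\medskip

\noindent
(ii) By Theorem \ref{robust} the error is $o(\eps)$ as soon as
$\delta^2+\delta_0=o(\eps)$. For comparison, the energy radiated up to time
$\tau/\eps$ is of order $\eps$.
\medskip

\noindent
(iii) The proof controls the whole solution, Maxwell field included, in the
energy norm up to $C(\eps^2+\delta)$; see (\ref{final}).
\medskip

\noindent
(iv) The theorems assume no smallness of the coupling, but we verify $(S)$ only
for the weak, $\eps$-independent couplings of Proposition \ref{example}. We do
not treat collisions, spinning solitons, or times $t\sim\eps^{-2}$, on which the
radiation reaction accumulates to order one.}
\end{remarks}

In Section \ref{self-sect} we expand the retarded field of a concentrated
current, and in Section \ref{approx-sect} we construct $\Psi^\eps$. The Lyapunov
function is introduced in Section \ref{lyap-sect}. Theorem \ref{mainthm} and
Corollary \ref{pulse} are proved in Section \ref{comp-sect}, and Theorem
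\ref{robust} in Section \ref{robust-sect}. Proposition \ref{example} is
independent of the rest and is left to an appendix. Constants may depend on $W$,
$a$, $\tau$, the solitons, and the bounds in (a)--(c), but never on $\eps$. We
write $\la y\ra=(1+y^2)^{1/2}$.

\section{Representation of the self-field}\label{self-sect}

In this section we fix one world line and omit its index. For a smooth function
$g(s)$ with bounded derivatives, constant for $s\le-1$, let $K[g]$ be the
retarded solution of $(\partial_s^2-\Delta_X)K=g(s)\delta(X-q(s))$. As a function
of $s$ and $Y=X-q(s)$ it is
\[ K[g](s,Y)=\frac{g(s-r)}{4\pi\,(r-Z\cdot v(s-r))},\qquad
 Z=Y+q(s)-q(s-r),\quad r=|Z| . \]
Let $K^{\rm rad}[g]$ be half the difference of the retarded and the advanced
solution. The following fact is due to Dirac \cite{Di}.

\begin{lemma}\label{dirac}
$K^{\rm rad}[g]$ is smooth and bounded with all derivatives. On the world line,
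the field of $A^{\rm rad}_\mu=K^{\rm rad}[Qu_\mu/\gamma]$ satisfies
$F^{\rm rad}u=(Q/6\pi)\big(u''-(u')^2u\big)$.
\end{lemma}
\pf Half the difference of the two fundamental solutions equals
$-(4\pi)^{-2}\int_{S^2}d^2n\,\delta'(s-n\cdot X)$. If the world line is
parametrized by $\theta=s'-n\cdot q(s')$, then
\[ K^{\rm rad}[g]=-\frac1{16\pi^2}\int_{S^2}d^2n\
 \partial_\theta\Big(\frac{g}{1-n\cdot v}\Big)\Big|_{\theta=s-n\cdot X}. \]
This proves the first claim. The electric field of $A^{\rm rad}$ is therefore
$(Q/16\pi^2)\int d^2n\,(1-n\otimes n)\,\partial_\theta^3q$. By covariance we may
assume $v=0$ at the given point. There
$\partial_\theta^3q=\ddot v+3(n\cdot\dot v)\dot v$, with dots denoting $d/ds$,
and the field equals $(Q/6\pi)\ddot v$. \eop

We need the structure of $K$ near $Y=0$. Put $Y=\rho n$ with $|n|=1$, and
$r=\rho z$. Then
\[ z=\Big|n+\int_0^zv(s-\rho z')\,dz'\Big| . \]
The right-hand side is a contraction in $z$, and the solution satisfies
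$z\ge1/2$. Hence it is smooth in $(s,\rho,n)\in\R\times\R\times S^2$, negative
$\rho$ included. It follows that
\begin{equation}\label{polar}
 K[g](s,\rho n)=\rho^{-1}{\sf k}(s,\rho,n),\qquad \rho>0,
\end{equation}
with $\sf k$ smooth. Reversing the signs of $\rho$ and $n$ leaves $Y$ unchanged
and turns $s-r$ into the advanced time. Thus the advanced solution is
$\rho^{-1}{\sf k}(s,-\rho,-n)$. For $s\le\tau$ and $|Y|$ beyond a fixed constant
the retarded time is less than $-1$, and $K$ is the potential of a uniformly
moving charge. Together with (\ref{polar}) this gives, for $s\le\tau$,
\begin{equation}\label{Kdecay}
 |\partial_s^l\partial^\beta K[g]|\le C|Y|^{-1-|\beta|}.
\end{equation}
Here $\partial^\beta$ is a derivative in $(s,X)$, whereas $\partial_s^l$ is taken
at fixed $Y$. The constant is proportional to the supremum of finitely many
derivatives of $g$.

For extended sources we use the coordinates $s=\eps t$ and $y=x-\eps^{-1}q(s)$,
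in which
\begin{equation}\label{dt}
 \partial_t=\eps\partial_s-v\cdot\nabla_y,\qquad \nabla_x=\nabla_y .
\end{equation}
A {\it profile} is a function $j(s,y)$, $s\le\tau$, which is independent of $s$
for $s\le-1$ and such that each $\partial_s^lj$ is bounded in the Schwartz space,
uniformly in $s$ and $\eps$. The retarded solution of
$(\partial_t^2-\Delta_x)A=j$ is a superposition of point sources,
\begin{equation}\label{Geps}
 G^\eps j(s,y)=\int d^3y'\ \eps K[j(\cdot,y')]\big(s,\eps(y-y')\big).
\end{equation}

\begin{lemma}\label{expansion}
For every profile and every derivative $\partial^\beta$ in $(t,x)$,
\begin{equation}\label{decay}
 |\partial_s^l\partial^\beta G^\eps j|\le C\la y\ra^{-1-|\beta|}.
\end{equation}
There are linear operators $G_0=(-\Delta_{\hat y})^{-1}$, $G_1$, $G_2$, local in
$s$, such that $G_n$ multiplies the parity in $y$ by $(-1)^n$ and
$|\partial_s^l\partial_y^\beta G_nj|\le C\la y\ra^{n-1-|\beta|}$. On time
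intervals where $v$ and $j$ are constant, $G_1j=G_2j=0$. If
$j=j^{(0)}+\eps j^{(1)}+\eps^2j^{(2)}$ with profiles $j^{(n)}$ of parity
$(-1)^n$, and $g=\int d^3y\,j^{(0)}$, then
\begin{align}
 G^\eps j&=(G_0+\eps G_1+\eps^2G_2)j+\eps K^{\rm rad}[g](s,\eps y)
 +\cO(\eps^3\la y\ra^2),\label{near}\\
 G^\eps j&=\eps K[g](s,\eps y)+\cO(\eps^3)\qquad\mbox{for }\eps|y|\ge d .
 \label{far}
\end{align}
All derivatives of the remainders obey the same bounds.
\end{lemma}
\pf Split the integral (\ref{Geps}) by means of $\chi(y-y')$. In the near part
use $y-y'$ as integration variable, so that $y$-derivatives fall on $j$. In the
far part differentiate the kernel and use (\ref{Kdecay}) and the rapid decay in
$y'$. This proves (\ref{decay}).

Let ${\sf k}_m(s,n)$ be the Taylor coefficients of $\sf k$ at $\rho=0$. They
depend only on derivatives of $g$ and $v$ at time $s$, and
\[ K[g]=\sum_{m\le2}|Y|^{m-1}{\sf k}_m(s,Y/|Y|)+\cO(|Y|^2) \]
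for all $Y$, also after differentiation in $s$. Split ${\sf k}_m$ into its part
of parity $(-1)^m$ in $n$ and the rest. The first part is, by definition, the
kernel of $G_m$. It is homogeneous of degree $m-1$, and the bound on $G_mj$
follows as before. For uniform motion and constant $g$ only ${\sf k}_0$ is
present, and it gives $g/(4\pi|\hat Y|\gamma^{-1})$, the kernel of
$(-\Delta_{\hat y})^{-1}$. By the formula for the advanced solution, the
remaining parts add up to the Taylor polynomial of $K^{\rm rad}[g]$ of degree one
at $Y=0$. Their contribution to (\ref{Geps}) is
\[ \eps\int d^3y'\,\big(1+\eps(y-y')\cdot\nabla_Y\big)
 K^{\rm rad}[j(\cdot,y')](s,0). \]
Since $\int j^{(1)}=0$ and $\int y\,j^{(0)}=0$, this equals
$\eps K^{\rm rad}[g](s,\eps y)+\cO(\eps^3\la y\ra^2)$. We obtain (\ref{near}),
and its $y$-derivatives by putting them on $j$. In (\ref{far}) the region
$\eps|y'|\ge d/2$ contributes less than any power of $\eps$. In the complement we
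expand $K$ in $\eps y'$ and use the same two cancellations. \eop

\section{Deformation of the solitons}\label{approx-sect}

We keep the index $k$ fixed and suppressed. Let $\chi_0(s)$ be smooth, equal to
$0$ for $s\le-1$ and to $1$ for $s\ge0$. Near the world line we define the
effective potential
\begin{equation}\label{abar}
 \bar a=\chi_0(s)\Big(a+\eps A^{\rm rad}+\eps\sum_{l\ne k}A_l^{\rm ret}\Big)
 +\ell(s)\cdot(X-q(s))\,ds,\qquad \bar f=d\bar a .
\end{equation}
The last term adds $\ell$ to the electric field. Since $Q\ne0$, there is a unique
$\ell$ for which
\begin{equation}\label{lorentz}
 Mu'=Q\bar fu\qquad\mbox{for all } s\le\tau .
\end{equation}
All derivatives of $\ell$ are bounded, and $\ell=0$ for $s\le-1$. By Lemma
\ref{dirac}, condition (c) says that $\ell=\cO(\eps^2)$ in $C^1[0,\tau]$. This is
the only place where (\ref{LD}) is used.

We look for $\phi$ in the form $e^{i\vartheta}\varphi(s,y)$, where
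\[ \vartheta=\eps^{-1}\int_0^s(p_0+\mathbf p\cdot v)\,ds'+\mathbf p\cdot y,\qquad
 p_\mu(s)=\omega u_\mu+\bar a_\mu(s,q(s)). \]
By (\ref{dt}), $\partial_t\vartheta=p_0+\eps\,\partial_s\mathbf p\cdot y$ and
$\nabla\vartheta=\mathbf p$. Hence
\begin{equation}\label{cn}
 \bar a_\mu(s,q+\eps y)-\partial_\mu\vartheta
 =-\omega u_\mu+\eps c^{(1)}_\mu+\eps^2c^{(2)}_\mu+\cO(\eps^3|y|^3),
\end{equation}
with $c^{(n)}$ a homogeneous polynomial of degree $n$ in $y$. In view of
(\ref{near}), the equations for $\varphi=\sum_{n\le2}\eps^n\varphi^{(n)}$ and its
current $j=\sum_{n\le2}\eps^nj^{(n)}$ are
\begin{equation}\label{formal}
 \cE:=\cD^\mu\cD_\mu\varphi-U'(\varphi)=0,\qquad
 j_\mu=\la i\varphi,\cD_\mu\varphi\ra,
\end{equation}
where $\cD_\mu=\partial_\mu-iC_\mu$ and
\[ C=-\omega u+\eps c^{(1)}+\eps^2c^{(2)}+(G_0+\eps G_1+\eps^2G_2)j . \]
We expand (\ref{formal}) in the explicit $\eps$ only, which includes the one in
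(\ref{dt}). The dependence of $q$ and $\bar a$ on $\eps$ is frozen. At order zero
(\ref{formal}) is solved by the moving soliton,
\[ \varphi^{(0)}=R_v,\qquad j^{(0)}_\mu=u_\mu\Omega_vR_v^2,\qquad
 \int d^3y\,j_\mu^{(0)}=Qu_\mu/\gamma . \]
Let us say that a function $F$ is of {\it type} $n$ if
$F(s,-y)=(-1)^n\overline{F(s,y)}$.

\begin{proposition}\label{deform}
There are profiles $\varphi^{(n)}$, $j^{(n)}$ of type $n$, $n=1,2$, such that
(\ref{formal}) holds modulo $\eps^3$. They vanish on time intervals during which
$\bar a$ vanishes near the world line.
\end{proposition}
\pf \underline{The linear problem.} At order $n$ and at each fixed $s$ we must
solve the linearization of the order zero equations. The source is built from
lower orders, and each of its terms contains a Schwartz factor. The order zero
equations are Lorentz covariant. We therefore use $\hat y$ as variable and refer
all vectors to the rest frame. With $\varphi^{(n)}=\eta+i\zeta$,
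$b=(-\Delta)^{-1}j^{(n)}$, and $\cB\zeta=R\nabla\zeta-\zeta\nabla R$ the problem
becomes
\begin{align*}
 (-\Delta+W+2R^2W'-\Omega^2)\eta-2\Omega R\,b_0&={\rm Re}\,{\sf g},&
 Hb_0+2\Omega R\,\eta&={\sf h}_0,\\
 (-\Delta+W-\Omega^2)\zeta-\cB^*\mathbf b&={\rm Im}\,{\sf g},&
 H\mathbf b-\cB\zeta&=\mathbf h ,
\end{align*}
where $W=W(R^2)$. Eliminating $b$ we get
\begin{equation}\label{reduced}
 L\eta={\rm Re}\,{\sf g}+2\Omega RH^{-1}{\sf h}_0,\qquad
 L_-\zeta={\rm Im}\,{\sf g}+\cB^*H^{-1}\mathbf h,
\end{equation}
with $L_-=-\Delta+W-\Omega^2-\cB^*H^{-1}\cB$. Both $L$ and $L_-$ are
self-adjoint, relatively compact perturbations of $-\Delta+1-\omega^2$. The
kernel of $L$ is given by $(S)$. For $\mathbf b=H^{-1}\cB\zeta$ the first
equation in (\ref{soliton}) yields
\[ (\zeta,L_-\zeta)\ge\int\big(R^2|\nabla(\zeta/R)-\mathbf b|^2
 +|\nabla\mathbf b|^2\big), \]
with equality for $\zeta\in C_0^\infty$ and by Fatou's lemma in general. Hence
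$\ker L_-=\R R$.

Consequently there are unique ${\sf m}_0\in\R$, ${\sf m}\in\R^3$ such that
(\ref{reduced}) becomes solvable when $i{\sf m}_0R+{\sf m}\cdot\nabla R$ is added
to $\sf g$. We take the solution orthogonal to the kernels. It is a Schwartz
function. Indeed, the potentials in $L$ and $L_-$ differ from $1-\omega^2$ by
$\cO(\la y\ra^{-1})$ with all derivatives, and the nonlocal terms decay rapidly
and lose no derivative. So each application of $(-\Delta+1-\omega^2)^{-1}$ gains
smoothness and one power of decay. Then $j^{(n)}=Hb-R^2b$ is a Schwartz function
as well. The solution operator is continuous on the Schwartz space and does not
depend on $s$. It therefore maps profiles to profiles. If $\bar a$ vanishes near
the world line on some time interval, then $v$ is constant there by
(\ref{lorentz}), and the sources vanish.
\smallskip

\underline{Parity.} Types add under products and are preserved by complex
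conjugation and by $\partial_s$. The factor $i$ and the operator $\nabla_y$ raise
the type by one, and $G_n$ raises it by $n$. If $\eps$ is assigned the type one,
then $\cD_\mu$ raises the type by one, and both equations in (\ref{formal}) are
of even type. Thus the source at order $n$ is of type $n$, provided the lower
orders have their types. By uniqueness the solution and the added term are of
type $n$, too. But $iR$ and $\nabla R$ are of type one. Hence no term has to be
added for $n=2$.
\smallskip

\underline{The first order.} So far we know that, modulo $\eps^2$,
\[ j_\mu=\la i\varphi,\cD_\mu\varphi\ra,\qquad
 \cE=\eps\,(i{\sf m}_0R_v+{\sf m}\cdot\nabla_yR_v) \]
with some real ${\sf m}_0(s)$, ${\sf m}(s)$. We integrate the order $\eps$ of the
identity
\begin{equation}\label{cons}
 \partial^\mu\la i\varphi,\cD_\mu\varphi\ra=\la i\varphi,\cE\ra
\end{equation}
over $y$ and find ${\sf m}_0\int R_v^2=dQ/ds=0$. Thus ${\sf m}_0=0$ and
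$\partial^\mu j_\mu=0$ modulo $\eps^2$. The operator $G^\eps$ commutes with
$\partial_\mu$ and inverts $\partial_t^2-\Delta$, and the derivatives of the
radiative term in (\ref{near}) are of order $\eps^2$. Therefore the field $F$ of
the potential $(G_0+\eps G_1)j$ satisfies $\partial^\mu F_{\mu\nu}=-j_\nu$ modulo
$\eps^2$. By (\ref{cn}) the field of $C$ is $F+\eps\bar f(s,q)$ to the same
order. The tensor (\ref{stress}), formed with $\varphi$, $\cD$, and $F$, thus
obeys
\[ \eps\partial_sT^{0i}+\partial_{y_l}(T^{li}-v_lT^{0i})
 =\eps\bar f^{i\mu}j_\mu+\la\cE,\cD_i\varphi\ra\qquad\mbox{modulo }\eps^2 . \]
The coefficients of $1$ and $\eps$ in $F$ are $\cO(\la y\ra^{-2})$ and
$\cO(\la y\ra^{-1})$. So the coefficient of $\eps$ in $T$ is
$\cO(\la y\ra^{-3})$, and its flux through large spheres tends to zero. For the
soliton at rest $T^{0i}=0$, $\partial_lT^{li}=0$, and $T=\cO(\la y\ra^{-4})$,
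whence $\int T^{li}=0$ (von Laue's argument). For the moving soliton this gives
$\int d^3y\,T^{\mu\nu}=Mu^\mu u^\nu/\gamma$. Integrating the order $\eps$ over
$y$ we arrive at
\[ M\frac{du^i}{ds}=\frac Q\gamma(\bar fu)^i
 +\int d^3y\,({\sf m}\cdot\nabla R_v)\,\partial_iR_v . \]
By (\ref{lorentz}) the integral vanishes for $i=1,2,3$. Hence ${\sf m}=0$. \eop

We now restore the index $k$, write $y_k=x-\eps^{-1}q_k(s)$, and set
\[ \phi_k=\chi(2\eps y_k/d)\,e^{i\vartheta_k}\varphi_k,\qquad A_k=G^\eps j_k . \]
The $\phi_k$ have disjoint supports. We define $\Psi^\eps(t)$, for
$0\le\eps t\le\tau$, as the state of the fields $\sum_k\phi_k$ and $\sum_kA_k$.
Let $D_\mu$ be the covariant derivative with this potential and $\Pi_k=D_0\phi_k$.
The field of $A_k$ is denoted by $F_k=(E_k,B_k)$. The symbol $\OS$ indicates a
bound in each Schwartz seminorm, centered at the soliton in question.

\begin{cor}\label{residual}
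For $0\le s\le\tau$,
\begin{gather}
 D^\mu D_\mu\phi_k-U'(\phi_k)=\OS(\eps^3),\qquad
 \la i\phi_k,D_\nu\phi_k\ra=j_{k\nu}+\OS(\eps^3),\label{res1}\\
 \partial^\mu F_{k\mu\nu}+j_{k\nu}
 =-\eps^3\,\partial_\nu G^\eps\partial_sj_k^{(2)0}.\label{res2}
\end{gather}
Moreover, $\|\cG(\Psi^\eps)\|_{L^{6/5}}\le C\eps^{5/2}$.
\end{cor}
\pf Apply (\ref{near}) to $A_k$ and (\ref{far}) to the other $A_l$. By
(\ref{abar}), (\ref{cn}), and the bound on $\ell$, on the support of $\phi_k$,
\[ a+\sum_lA_l-\partial\vartheta_k=C+\cO(\eps^3\la y_k\ra^3). \]
This may be differentiated once in $t$ and arbitrarily often in $x$. The cutoff
causes an error smaller than any power of $\eps$. Thus (\ref{res1}) follows from
Proposition \ref{deform}. By (\ref{cons}), $\partial_\mu j_k^\mu$ vanishes modulo
$\eps^3$, so it equals its top term $\eps^3\partial_sj_k^{(2)0}$. This is
(\ref{res2}). The right-hand side of (\ref{res2}) is $\cO(\eps^3\la y_k\ra^{-2})$
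by (\ref{decay}). Since its source vanishes for $s\le-1$, the kernel in
(\ref{Geps}) vanishes for $\eps|y-y'|\ge C$, and there is rapid decay for
$\eps|y_k|\ge2C$. Finally, the $L^{6/5}$-norm of $\la y\ra^{-2}$ over
$\eps|y|\le2C$ is $\cO(\eps^{-1/2})$. \eop

\section{A Lyapunov function}\label{lyap-sect}

The solitons of a true solution drift relative to those of $\Psi^\eps$. To allow
for this we introduce parameters $\lambda=(\xi_k,\theta_k)_{k=1}^N$, with
$\xi_k\in\R^3$, $\theta_k\in\R$, and $\eps|\xi|\le d$. Let
\[ g_k=a(s,q_k+\eps\xi_k)-a(s,q_k),\qquad
 \Theta_k=\theta_k+\mathbf g_k\cdot(y_k-\xi_k), \]
and define
\[ \Psi_\lambda=\sum_k\Big(e^{i\Theta_k}\phi_k(t,x-\xi_k),\
 e^{i\Theta_k}\Pi_k(t,x-\xi_k),\ \bA_k(t,x-\xi_k),\ E_k(t,x-\xi_k)\Big). \]
Thus $\Psi_0=\Psi^\eps$. Quantities belonging to $\Psi_\lambda$ carry the index
$\lambda$. In particular $A_\lambda=\sum_kA_k(t,x-\xi_k)$, and $\phi_{k,\lambda}$
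is the $k$-th summand of $\phi_\lambda$. We abbreviate
$\YY=\mathbb X+\Gamma_{A_{\lambda0}}$ and
$\varrho=\sum_k\la y_k-\xi_k\ra^{-1}$.

\begin{lemma}\label{shifted}
At fixed $\lambda$ we have $\partial_t\Psi_\lambda=\YY(\Psi_\lambda)+r'$ with
$r'=r-\sum_k\kappa_k\partial_{\theta_k}\Psi_\lambda$. The third component of $r$
vanishes, and
\[ |\kappa_k|\le C\eps|\xi|,\qquad
 \|r\|+\|\cG(\Psi_\lambda)\|_{L^2}\le C(\eps^3+\eps^2|\xi|). \]
\end{lemma}
\pf Put $\kappa_k=g_{k0}+\mathbf g_k\cdot v_k$. On the support of
$\phi_{k,\lambda}$, for $l\ne k$, (\ref{decay}) gives
$A_l(t,x-\xi_l)-A_l(t,x-\xi_k)=\cO(\eps^2|\xi|)$. Also
$a(s,\eps x)-a(s,\eps x-\eps\xi_k)=g_k+\cO(\eps^2|\xi|\,|y_k-\xi_k|)$ and
$\partial_sg_k=\cO(\eps|\xi|)$. Therefore
\begin{equation}\label{shiftpot}
 (a+A_\lambda)(t,x)-\partial\Theta_k-\Big(a+\sum_lA_l\Big)(t,x-\xi_k)
 =\kappa_k\,dt+\cO\big(\eps^2|\xi|\la y_k-\xi_k\ra\big),
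\end{equation}
together with all $x$-derivatives. Up to the constant $\kappa_k$ in the time
component and the stated error, the shifted soliton thus sees the shifted
potential. The claim follows from Corollary \ref{residual}. \eop

We localize the velocity and the frequency of each soliton through
\[ V=\sum_k\chi_kv_k,\qquad \Lambda=\sum_k\chi_k\,\omega_k/\gamma_k,\qquad
 \alpha_\lambda=-\sum_k(A_{k0}+v_k\cdot\bA_k)(t,x-\xi_k), \]
where $\chi_k=\chi_k(\eps t,\eps x)$. The $\chi_k$ have disjoint supports, and
$\chi_k=1$ for $\eps|y_k-\xi_k|\le d$. Let
\begin{equation}\label{Hdef}
 \cH(\Psi)=\int d^3x\,\big(T^{00}-V_iT^{0i}-\Lambda\sigma
 +\alpha_\lambda\sigma+\nabla\alpha_\lambda\cdot E\big),
\end{equation}
where
\[ T^{00}=\tfrac12(|\Pi|^2+|\bD\phi|^2+E^2+B^2)+U(\phi),\qquad
 T^{0i}=-\la\Pi,D_i\phi\ra+(E\times B)_i . \]
The last two terms of (\ref{Hdef}) are the weak form of
$\int\alpha_\lambda\cG$, and we use this notation for them. By $(U)$ and
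Sobolev's inequality, $T^{\mu\nu}$ and $J^\mu$ are $C^3$-maps from $\cX$ to
$L^1$. Their derivatives are bounded on bounded sets, uniformly in $t$ and
$\eps$, and the same holds for $\cH$. For any map $\Phi$ we write
\[ \Phi(\Psi|\Psi_\lambda)=\Phi(\Psi)-\Phi(\Psi_\lambda)-\Phi'(\Psi_\lambda)w,
 \qquad w=\Psi-\Psi_\lambda=(\psi,\varpi,b,e). \]
Our Lyapunov function is $\cN=\cH(\Psi|\Psi_\lambda)$.

We first show that $\Psi_\lambda$ is almost a critical point. The gradient
$\cR=\cH'(\Psi_\lambda)$ contains the radiation field, which is why its
$E$-component is estimated in $L^\infty$ rather than in $L^2$.

\begin{lemma}\label{gradient}
Write $\cR=(\cR_\phi,\cR_\Pi,\cR_A,\cR_E)$. Then
\[ \|(\cR_\phi,\cR_\Pi)\|_{L^2\cap L^\infty}+\|\cR_E\|_{L^\infty}
 +\|\partial_\lambda\cR\|_{\cX^*}
 +\|\partial_t\alpha_\lambda-V\cdot E_\lambda\|_{L^\infty}\le C\eps . \]
\end{lemma}
\pf With all fields taken from $\Psi_\lambda$,
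\begin{align*}
 \cR_\phi&=-\bD^2\phi+U'(\phi)-\bD\cdot(V\Pi)-i(\Lambda-\alpha_\lambda)\Pi,&
 \cR_A&=\curl(B-V\times E)-\bJ+V\sigma,\\
 \cR_\Pi&=\Pi+V\cdot\bD\phi+i(\Lambda-\alpha_\lambda)\phi,&
 \cR_E&=E+V\times B+\nabla\alpha_\lambda .
\end{align*}
For the soliton (\ref{moving}), the operator $D_0+v\cdot\bD$ acts on $\phi$ and
on $\Pi$ as multiplication by $-i\Omega_v/\gamma$. Hence the two expressions on
the left vanish for it, if $V=v$, $\Lambda=\omega/\gamma$, and
$\alpha_\lambda=\alpha_v/\gamma$. On the support of $\phi_{k,\lambda}$ we remove
the phase $\Theta_k+\vartheta_k(t,x-\xi_k)$, whose $\lambda$-derivatives are
$\cO(\la y_k-\xi_k\ra)$. Then $\phi$ and $\Pi$ differ from their values for the
soliton by $\OS(\eps)$. By (\ref{near}), (\ref{cn}), and (\ref{shiftpot}), the
vector potential and $\alpha_\lambda$ differ from theirs by
$\cO(\eps\la y_k-\xi_k\ra^3)$. These bounds persist under differentiation in $x$
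and $\lambda$. Thus $\cR_\phi$, $\cR_\Pi$, and their $\lambda$-derivatives are
$\OS(\eps)$.

For the other two components we use $\eps\partial_s=\partial_t+v_k\cdot\nabla$ on
the $k$-th field, and
\[ \curl(B_k-v_k\times E_k)
 =\eps\partial_sE_k+(\curl B_k-\partial_tE_k)-v_k\dv E_k . \]
With the $k$-th field evaluated at $x-\xi_k$ this gives
\begin{align*}
 \cR_E&=\sum_k\big[-\eps\partial_s\bA_k+(V-v_k)\times B_k\big],\\
 \cR_A&=\sum_k\big[\eps\partial_sE_k-\curl((V-v_k)\times E_k)\big]+\tilde\cR .
\end{align*}
Here $\tilde\cR$ collects the right-hand side of (\ref{res2}) and the error in
the current from (\ref{res1}) and (\ref{shiftpot}), so that
$\partial_\lambda\tilde\cR=\cO(\eps\varrho^3)$. Now
$|V-v_k|\le C\eps|y_k-\xi_k|$ and $|\nabla V|\le C\eps$. By (\ref{decay}),
\[ |\cR_E|\le C\eps\varrho,\qquad|\partial_\lambda\cR_E|\le C\eps\varrho^2,\qquad
 |\partial_\lambda\cR_A|\le C\eps\varrho^3 . \]
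Since $\varrho^2\in L^2$ and $\varrho^3\in L^{6/5}$, the bound on
$\partial_\lambda\cR$ follows. Finally,
$\partial_t\alpha_\lambda-V\cdot E_\lambda
=(\partial_t+V\cdot\nabla)\alpha_\lambda-V\cdot\cR_E$, and on the $k$-th term of
$\alpha_\lambda$ the operator in brackets equals
$\eps\partial_s+(V-v_k)\cdot\nabla$. \eop

Next we deduce from $(S)$ the positivity of the Hessian at every velocity. Let
$\Psi_v=(\phi_v,\dots)$ be the state (\ref{moving}) at $t=0$. Let $\cH_v$ be
(\ref{Hdef}) with $a=0$, $V=v$, $\Lambda=\omega/\gamma$, and $\alpha_v/\gamma$ in
place of $\alpha_\lambda$. For $w\in\cX$ put $\sigma_w=\sigma'(\Psi_v)w$ and
$\eta=\la\phi_v,\psi\ra/R_v$.

\begin{lemma}\label{single}
Assume $(S)$, and let $0\ne w\in\cX$ satisfy
\[ \dv b=0,\quad \dv e=\sigma_w,\quad \int\sigma_w=0,\quad
 \int\eta R_v\nabla R_v=0,\quad \int\la\psi,i\phi_v\ra=0 . \]
Then $\cH_v''(\Psi_v)(w,w)>0$.
\end{lemma}
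\pf Where $\phi\ne0$ write $\phi=\rho e^{i\Theta}$,
$e^{-i\Theta}\Pi=p_1+ip_2$, and $e^{-i\Theta}\bD\phi=\nabla\rho+i\mathbf k$, so
that $\sigma=-\rho p_2$ and $\mathbf k=\rho(\nabla\Theta-\bA)$. Let $\parallel$
and $\perp$ refer to the direction of $v$, and let $\hat\nabla$ be the gradient
in $\hat y$, so that $|\hat\nabla\rho|^2=|\nabla\rho|^2-(v\cdot\nabla\rho)^2$.
Completing squares, we have for every real function $\Xi$ the pointwise identity
\begin{align}
 &T^{00}-v_iT^{0i}-\gamma^{-1}(\Xi\sigma+\nabla\Xi\cdot E)\nonumber\\
 &\qquad=\tfrac12|\hat\nabla\rho|^2+U(\rho)-\tfrac12\Xi^2\rho^2
 -\tfrac12|\hat\nabla\Xi|^2+\tfrac12|Z|^2,\label{squares}
\end{align}
where $Z$ has the components
\begin{gather*}
 p_1+v\cdot\nabla\rho,\qquad \mathbf k+p_2v,\qquad \gamma^{-1}p_2+\Xi\rho,\\
 B-v\times E,\qquad E_\parallel-\gamma^{-1}\nabla_\parallel\Xi,\qquad
 \gamma^{-1}E_\perp-\nabla_\perp\Xi .
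\end{gather*}
For $\Xi=\Omega_v$ the left-hand side is the density of $\cH_v$, and $Z=0$ at
$(\Psi_v,\Omega_v)$.

Let $\beta\in\R+\dot H^1$. We differentiate (\ref{squares}) twice along
$(\Psi_v+zw,\Omega_v+z\beta)$ at $z=0$ and integrate, at first for arbitrary $w$
with $\psi\in C_0^\infty$. The first derivative of $\rho$ is $\eta$. Its second
derivative has compact support and drops out by (\ref{soliton}). With $Z_1$ the
first derivative of $Z$ we obtain, with equality,
\begin{equation}\label{second}
 \cH_v''(w,w)-\frac2\gamma\int(\beta\sigma_w+\nabla\beta\cdot e)
 \ge I(\eta,\beta)+\int|Z_1|^2,
\end{equation}
where, omitting the index $v$,
\[ I(\eta,\beta)=\int\Big(|\hat\nabla\eta|^2+(W+2R^2W'-\Omega^2)\eta^2
 -4\Omega R\eta\beta-R^2\beta^2-|\hat\nabla\beta|^2\Big). \]
By density and Fatou's lemma, (\ref{second}) holds for all $w\in\cX$. Under our
hypotheses the integral on its left-hand side vanishes.

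Pass to the variable $\hat y$ and write $\beta=c\,\Omega+\beta_0$ with
$\beta_0\in\dot H^1$. Since $(-\Delta+R^2)\Omega=0$, we have
$\int(R^2\beta^2+|\hat\nabla\beta|^2)=c^2\omega Q+(\beta_0,H\beta_0)$. Maximizing
over $c$ and $\beta_0$ gives $\max_\beta I(\eta,\beta)=\gamma^{-1}\cQ(\eta)$.

Suppose that $\cH_v''(w,w)\le0$. By $(S)$, $\eta$ is a linear combination of the
$\partial_iR_v$, and by the fourth hypothesis $\eta=0$. Taking $\beta=0$ in
(\ref{second}) we get $Z_1=0$. Thus $e=0$ and $\curl b=0$, so $b=0$, and the
variations of $p_1$, $p_2$, and $\mathbf k$ vanish. Then the variation of
$\Theta$ is constant, and it is zero by the last hypothesis. Hence $w=0$. \eop

For $N$ solitons we impose the conditions
\begin{equation}\label{orth}
 \int(|\phi|^2-|\phi_\lambda|^2)\,\nabla R_{k,v_k}(y_k-\xi_k)=0,\qquad
 \dv b=0,\qquad \int\la\psi,i\phi_{k,\lambda}\ra=0,
\end{equation}
and we set $\Delta_k=\int\chi_k\,(\sigma(\Psi)-\sigma(\Psi_\lambda))$.

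\begin{proposition}\label{coercive}
There are $c,C>0$ with the following property. If $\eps\le c$, $\|w\|\le c$,
$\cG(\Psi)=0$, and (\ref{orth}) holds for all $k$, then
\[ c\|w\|^2\le\cN+C\Big(\sum_k\Delta_k^2+\|\cG(\Psi_\lambda)\|_{L^2}^2\Big). \]
\end{proposition}
\pf Otherwise the inequality fails with $c=1/n$, $C=n$ for some $\eps_n$, $t_n$,
$\lambda_n$, and $w_n\ne0$. Let $\bar w_n=w_n/\|w_n\|$. Since
$\cN=\frac12\cH''(\Psi_\lambda)(w,w)+\cO(\|w\|^3)$, it follows that
\begin{equation}\label{contra}
 \limsup\cH''(\bar w_n,\bar w_n)\le0,\qquad
 |\Delta_k|+\|\cG(\Psi_\lambda)\|_{L^2}=o(\|w_n\|).
\end{equation}
We split $\cH''(w,w)=\int({\cal P}+{\cal C})$, where
\begin{align*}
 {\cal P}={}&|\varpi|^2+|\bD_\lambda\psi|^2+|\psi|^2
 +2\la\varpi,V\cdot\bD_\lambda\psi+i\Lambda\psi\ra\\
 &+|e|^2+|\curl b|^2+2e\cdot(V\times\curl b).
\end{align*}
Because $V^2+\Lambda^2\le\max_k\big(1-(1-\omega_k^2)(1-\bar v^2)\big)<1$, the
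form $\cal P$ is pointwise positive definite. The potentials are bounded and
$\dv b=0$, so $\int{\cal P}\ge c_0\|w\|^2$ with $c_0>0$. Each term of $\cal C$ is
a product of $\psi$ or $b$ with one of $\psi$, $b$, $\varpi$, $\bD_\lambda\psi$.
Its coefficient is $\cO(\varrho)$, and it decays rapidly whenever $b$ is
involved. Thus the integral of $\cal C$ outside the balls $|y_k-\xi_k|\le\rho$ is
$\cO(\rho^{-1})\|w\|^2$.

For each $k$ translate $y_k-\xi_k$ to the origin, and multiply the matter fields
by the affine phase factor which turns the phase
$\Theta_k+\vartheta_k(t,x-\xi_k)$ into that of $\phi_{v_k}$. Along a subsequence
$v_k$ converges, and $\bar w_n$ converges weakly in $\cX$ to some $w^{(k)}$. The
phase factor cancels $\mathbf a$ in the limit, so the coefficients of $\cH''$
converge locally uniformly to those of $\cH_{v_k}''$. We have
$\dv e=\sigma(\Psi)-\sigma(\Psi_\lambda)+\cG(\Psi_\lambda)$. By (\ref{orth}) and
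(\ref{contra}), $w^{(k)}$ therefore satisfies the five conditions of Lemma
\ref{single}.

By Rellich's theorem, $\int{\cal C}(\bar w_n)$ converges to the sum of the
corresponding integrals for the $w^{(k)}$. For $\cal P$ we use weak lower
semicontinuity on the $N$ disjoint balls and let $\rho\to\infty$. This gives
$\sum_k\cH_{v_k}''(w^{(k)},w^{(k)})\le0$, so all $w^{(k)}$ vanish. But then
$\int{\cal C}(\bar w_n)\to0$ and $\liminf\cH''(\bar w_n,\bar w_n)\ge c_0$,
contradicting (\ref{contra}). \eop

\section{Comparison of the field and the particle dynamics}\label{comp-sect}

We prove Theorem \ref{mainthm}. For part (i), add
$\nabla\Delta^{-1}\cG(\Psi^\eps(0))$ to the electric field of $\Psi^\eps(0)$. By
Corollary \ref{residual} this field is in $H^1$, with $L^2$-norm
$\cO(\eps^{5/2})$. For part (ii) we estimate
\[ m(t)=\|w(t)\|+\eps|\xi(t)|+\eps^2 . \]

\underline{Choice of $\lambda$ and of the gauge.} We satisfy the three conditions
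in (\ref{orth}) in turn. The first one depends neither on the gauge nor on
$\theta$. Up to $\cO(\eps+\|w\|)$, its Jacobian with respect to $\xi$ is block
diagonal, with the positive definite blocks $2\int R_v\nabla R_v\otimes\nabla R_v$.
The implicit function theorem gives a $C^1$-function $\xi(t)$ with
$|\xi(0)|\le C\delta$.

Next we make the gauge transformation $\phi\to e^{ig}\phi$, $A\to A+dg$, with
$\nabla g$ the longitudinal part of $\bA_\lambda-\bA$. The time derivative of
$\bA_\lambda-\bA$ is in $H^1$. So we can normalize $g$ by
$\dot g\in\dot H^1\cap\dot H^2$, and the result is again a solution, now with
$\dv b=0$. At $t=0$ we have $\|\nabla g\|_{\dot H^1}\le C\delta$, hence
$|g(x)-g(x')|\le C\delta|x-x'|^{1/2}$. If $\theta_k$ is taken to be the value of
$g$ at the $k$-th soliton, then $\|w(0)\|\le C\delta$.

Finally we change $\theta_k$ by $\cO(\delta)$ to meet the third condition, whose
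Jacobian is $-\int R_v^2+\cO(\eps+\|w\|)$. Thus
\begin{equation}\label{initial}
 \|w(0)\|+|\xi(0)|\le C\delta .
\end{equation}
The construction continues, with $\lambda\in C^1$, as long as $m(t)$ stays below
a small constant $m_0$ which does not depend on $\eps$. We work on such a time
interval, within $[0,\tau/\eps]$.
\smallskip

\underline{Estimate of $\dot\lambda$.} Let $b_0=A_0-A_{\lambda0}$. By Lemma
\ref{shifted},
\begin{equation}\label{wdot}
 \dot w=\YY(\Psi)-\YY(\Psi_\lambda)+\Gamma_{b_0}\Psi-r'
 -\dot\lambda\cdot\partial_\lambda\Psi_\lambda,
\end{equation}
where $|\kappa_k|\le Cm$ and $\|r\|+\|\cG(\Psi_\lambda)\|_{L^2}\le C\eps m$. The
identity $\partial_t|\phi|^2=2\la\phi,\Pi\ra$ holds for $\Psi$ and, at fixed
$\lambda$, for $\Psi_\lambda$. Differentiating the first condition in
(\ref{orth}) we thus find $|\dot\xi|\le C\|w\|$. The third component of
(\ref{wdot}) reads
$\dot b=-e+\nabla b_0-\dot\xi\cdot\partial_\xi\bA_\lambda$. Since $\dot b$ is
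orthogonal to gradients, $\|\nabla b_0\|_{L^2}\le C\|w\|$. Now we differentiate
the third condition and insert the first component of (\ref{wdot}). This gives
$|\dot\theta|\le Cm$. Altogether
\begin{equation}\label{lambdadot}
 |\dot\lambda|+\|b_0\|_{L^6}\le Cm .
\end{equation}

\underline{Estimate of $\dot\cN$.} Let
$\cK(\Psi)=\partial_t\cH(\Psi)+\cH'(\Psi)\YY(\Psi)$ for $\Psi\in\cX^1$, at fixed
$\lambda$. Along the vector field $\YY$, whether or not $\cG=0$, one has
$\partial_t\cG=0$ and
\begin{equation}\label{balance}
 \partial_\mu J^\mu=0,\qquad \partial_\mu T^{\mu0}=\eps f^{0\mu}J_\mu,\qquad
 \partial_\mu T^{\mu i}=\eps f^{i\mu}J_\mu+\cG E_i .
\end{equation}
The derivatives of $V$ and $\Lambda$ are $\cO(\eps)$. Hence
\begin{equation}\label{K}
 \cK(\Psi)=\eps\cK_1(\Psi)+\int(\partial_t\alpha_\lambda-V\cdot E)\,\cG(\Psi),
\end{equation}
where $\cK_1$ is the integral of a linear combination of the $T^{\mu\nu}$ and
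$J^\mu$ with bounded coefficients.

We differentiate $\cN=\cH(\Psi)-\cH(\Psi_\lambda)-\cR w$, first at fixed
$\lambda$. By gauge invariance $\cH'(\Psi)\Gamma_{b_0}\Psi=0$, so the first two
terms give $\cK(\Psi)-\cK(\Psi_\lambda)-\cR r'$. From the definition of $\cK$,
\[ (\partial_t\cR)w=\cK'(\Psi_\lambda)w-\cR\,\YY'(\Psi_\lambda)w
 +\cH''(\Psi_\lambda)(r',w). \]
We use (\ref{wdot}) and add the dependence on $\lambda$, in which the two terms
$\cR\,\partial_\lambda\Psi_\lambda$ cancel. Since $\cG(\Psi)=0$, the result is
\begin{align}
 \dot\cN={}&\cK(\Psi|\Psi_\lambda)-\cR\,\YY(\Psi|\Psi_\lambda)
 -\cH''(\Psi_\lambda)(r',w)-\cR\,\Gamma_{b_0}\Psi\nonumber\\
 &-\dot\lambda\cdot\Big((\partial_\lambda\cR)w
 +\int\partial_\lambda\alpha_\lambda\,\cG(\Psi_\lambda)\Big)
 \ =:\ I_1+\dots+I_5 .\label{Ndot}
\end{align}
We claim that each $I_n$ is $\cO(\eps m^2)$, using Lemma \ref{gradient}
throughout. By (\ref{K}),
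\[ I_1=\eps\cK_1(\Psi|\Psi_\lambda)
 -\int(\partial_t\alpha_\lambda-V\cdot E_\lambda)\la i\psi,\varpi\ra
 +\int(V\cdot e)\,\cG(\Psi_\lambda), \]
and the claim is clear. In $I_2$ only the second and fourth components of
$\YY(\Psi|\Psi_\lambda)$ are nonzero. They are
\[ -2ib\cdot\bD_\lambda\psi-|b|^2\phi-U'(\phi|\phi_\lambda)\quad\mbox{and}\quad
 -\la i\psi,\bD_\lambda\psi\ra+b\,(|\phi|^2-|\phi_\lambda|^2). \]
These are $\cO(\|w\|^2)$ in $L^1+L^2$ and in $L^1$, respectively, and they are
paired with $\cR_\Pi$ and $\cR_E$. As $\cH$ does not depend on $\theta$,
\[ I_3=-\cH''(\Psi_\lambda)(r,w)+\sum_k\kappa_k(\partial_{\theta_k}\cR)w , \]
which has the claimed size. Gauge invariance gives
$\cR\,\Gamma_{b_0}\Psi_\lambda=0$, so that
\[ |I_4|=\Big|\int\la\cR_\phi,ib_0\psi\ra+\la\cR_\Pi,ib_0\varpi\ra\Big|
 \le C\eps\|b_0\|_{L^6}\|w\| . \]
For $I_5$ we use (\ref{lambdadot}) and
$|\partial_\lambda\alpha_\lambda|\le C\varrho^2$. Thus $|\dot\cN|\le C\eps m^2$.
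\smallskip

\underline{Conclusion.} By (\ref{res1}) and parity,
$\int\chi_k\sigma(\Psi_\lambda)=Q_k+\cO(\eps^2)$. The field $\phi_\lambda$
vanishes where $\chi_k$ is not locally constant, so charge conservation gives
$|\frac d{dt}\int\chi_k\sigma(\Psi)|\le C\eps\|w\|$. With (\ref{lambdadot}),
\[ |\Delta_k(t)|+\eps|\xi(t)|\le Cm(0)+C\eps\int_0^tm(t')\,dt' . \]
We insert this and the bound on $\dot\cN$ into Proposition \ref{coercive}. Since
$\eps t\le\tau$ and $|\cN(0)|\le Cm(0)^2$,
\[ m(t)^2\le Cm(0)^2+C\eps\int_0^tm(t')^2\,dt' . \]
Gronwall's inequality and (\ref{initial}) yield
\begin{equation}\label{final}
 \|\Psi(t)-\Psi_{\lambda(t)}(t)\|+\eps|\xi(t)|+|\dot\xi(t)|\le C(\eps^2+\delta).
\end{equation}
If $\eps_1$ and $\delta_1$ are small, then $m$ never reaches $m_0$, and
(\ref{final}) holds on all of $[0,\tau/\eps]$.

With $x_k=\eps^{-1}q_k+\xi_k$ we obtain (\ref{shape}) and (\ref{track}). By
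(\ref{res1}), (\ref{shiftpot}), and (\ref{final}), the integral in
(\ref{current}) equals
\[ \sum_k\int d^3y\ h(q_k+\eps y)\,j_k^\mu(s,y)
 +\cO(\eps^2+\delta)\|h\|_{C^1}. \]
Since $j_k^{(0)}$ is even and $j_k^{(1)}$ is odd, Taylor expansion of $h$ gives
(\ref{current}). This proves Theorem \ref{mainthm}. \eop

\noindent{\bf Proof of Corollary \ref{pulse}\,:} Equation (\ref{LLeq}) is a
regular perturbation of the Lorentz force equation, whose solutions are global
because $f$ is bounded. For small $\eps$ its solution therefore exists up to time
$\tau+1$, has uniformly bounded derivatives, and satisfies (\ref{LD}) up to
$\cO(\eps^2)$ in $C^1$. For $s\le0$ it is the straight line $sv^0$. After a
modification for $s>\tau$ it is an admissible family. Along the half-line $s<0$,
both $a$ and $A^{\rm rad}$ vanish near the world line, and so does $\bar a$. By
Proposition \ref{deform} there is no deformation for $s\le0$. Hence
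$\Psi^\eps(0)$ differs from the soliton only in the tails of $\phi$ and $\Pi$, by
less than any power of $\eps$, and Theorem \ref{mainthm} applies. \eop

\section{Perturbations of small energy}\label{robust-sect}

To prove Theorem \ref{robust} we feed (\ref{final}) into the conservation laws.
Let $\delta_2=\eps^2+\delta^2+\delta\sqrt\eps$, so that
$m^2+m\sqrt\eps\le C\delta_2$. For a component $\Sigma$ of $T$ or $J$ we write
\[ [h\Sigma]=\int d^3x\ h(s,\eps x)\big(\Sigma(\Psi)-\Sigma(\Psi^\eps)\big). \]
Let $\Sigma_k=\cO(\la y_k\ra^{-4})$ be the same density formed from $\phi_k$,
$D\phi_k$, and $F_k$ alone.

\begin{lemma}\label{moments}
If $\|h(s,\cdot)\|_{C^2}\le1$ and $h$ vanishes at all $q_k(s)$, then
\[ [h\Sigma]=\sum_k\eps\xi_k\cdot\nabla h(q_k)\int\Sigma_k+\cO(\delta_2). \]
\end{lemma}
\pf For every $k$ we have $|h|\le C\eps|\xi|+C\min(1,\eps|y_k-\xi_k|)$. Hence
$\|h\varrho^2\|_{L^2}\le C(m+\sqrt\eps)$. The part of
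$\Sigma(\Psi)-\Sigma(\Psi_\lambda)$ which is linear in $w$ is bounded by
$\varrho^2$ times a function of $L^2$-norm $C\|w\|$, and the rest is
$\cO(\|w\|^2)$ in $L^1$. So we may replace $\Psi$ by $\Psi_\lambda$ at the cost
of $C\delta_2$.

By (\ref{shiftpot}), $\Sigma(\Psi_\lambda)$ is the sum of the
$\Sigma_k(x-\xi_k)$, of an error $\cO(\eps^2|\xi|)$ in $L^1$, and of products of
two fields $F_k(x-\xi_k)$, $F_l(x-\xi_l)$ with $k\ne l$. By (\ref{decay}), the
$\xi$-derivative of such a product has $L^1$-norm $\cO(\eps^2|\log\eps|)$. Up to
$Cm\sqrt\eps$ we are left with
\[ \sum_k\int d^3x\,\big(h(\eps x+\eps\xi_k)-h(\eps x)\big)\Sigma_k(x). \]
The claim follows by Taylor expansion, since
$\int\min(1,\eps|y|)\la y\ra^{-4}\le C\sqrt\eps$. \eop

The solution $\Psi$ satisfies (\ref{balance}) with $\cG=0$. By Lemma
\ref{shifted} so does $\Psi^\eps$, up to $\cO(\eps^3)$ in $L^1$. With derivatives
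taken in $(s,X)$,
\begin{align*}
 \frac d{ds}[hJ^0]&=[\partial_\mu h\,J^\mu]+\cO(\eps^2),\\
 \frac d{ds}[hT^{0\nu}]&=[\partial_\mu h\,T^{\mu\nu}]+[hf^{\nu\mu}J_\mu]
 +\cO(\eps^2).
\end{align*}
Let $h_k^\nu=\chi_k\,f^{\nu i}(s,q_k)(X-q_k)_i$, and consider
\[ {\sf Q}_k=[\chi_kJ^0],\qquad
 {\sf P}_k^\nu=[\chi_kT^{0\nu}]-[h_k^\nu J^0],\qquad
 {\sf X}_k=[\chi_k(X-q_k)T^{00}]. \]
In $d{\sf P}_k^\nu/ds$ the coefficient of $J^i$ is
$\chi_kf^{\nu i}-\partial_ih_k^\nu$, which vanishes on the world lines. The
coefficient of $J^0$ is a multiple of $\chi_k$ plus a function which vanishes
there. Similarly, $d{\sf X}^i_k/ds$ equals $[\chi_kT^{0i}]-v_k^i[\chi_kT^{00}]$
plus terms to which Lemma \ref{moments} applies. Hence
\[ \Big|\frac d{ds}({\sf Q}_k,{\sf P}_k,{\sf X}_k)\Big|
 \le C\big(|{\sf Q}_k|+|{\sf P}_k|+\eps|\xi|+\delta_2\big). \]
Since $\int T_k^{00}\ge c>0$, the lemma also gives
$\eps|\xi_k|\le C(|{\sf X}_k|+\delta_2)$. At $s=0$ we have
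$\eps|\xi|\le C\eps\delta$ by (\ref{initial}), so all three quantities are
$\cO(\delta_0+\delta_2)$ there. By Gronwall's inequality they remain so up to
time $\tau$, and hence $\eps|\xi|\le C(\delta_0+\delta_2)$. This is the first
claim of Theorem \ref{robust}. For the second, write $h$ as
$\sum_kh(q_k)\chi_k$ plus a function vanishing at all $q_k$. Then
$[hJ^0]=\cO(\delta_0+\delta_2)\|h\|_{C^2}$, while $\Psi^\eps$ itself satisfies
(\ref{current}) with $\delta=0$. \eop

\section{Appendix: Proof of Proposition \ref{example}}

We continue a stable solitary wave of the uncoupled equation to positive
coupling, as in \cite{Lo}. The following facts are proved in
\cite[Sec.~2]{KOPV}; see also \cite{LR}. For $0<\mu<3/16$ the equation
\[ -\Delta P+\mu P-P^3+P^5=0\quad\mbox{on }\R^3 \]
has a unique positive radial solution $P\in H^1$, which depends smoothly on
$\mu$. The operator $L^0=-\Delta+\mu-3P^2+5P^4$ has exactly one negative
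eigenvalue, and its kernel is spanned by the $\partial_iP$. Finally,
$n=\|P\|_{L^2}^2\to\infty$ as $\mu\to3/16$. By the maximum principle $P<1$.

Put $\omega=\sqrt{1-\mu}$. Since $\omega n\to\infty$ at the left end of the
interval of frequencies, we can fix $\omega$ with $d(\omega n)/d\omega<0$. The
function $\eta_0=\partial_\omega P/2\omega$ solves $L^0\eta_0=P$. With
$\nu=(P,\eta_0)$ our choice means that $n+4\omega^2\nu<0$, and in particular
$(\eta_0,L^0\eta_0)=\nu<0$. Write $\eta=c\,\eta_0+\eta_1$ with $(P,\eta_1)=0$.
Then $\eta_1$ is $L^0$-orthogonal to the negative direction $\eta_0$. Therefore
$(\eta_1,L^0\eta_1)\ge0$, with equality only on $\ker L^0$. It follows that
\[ \cQ^0(\eta):=(\eta,L^0\eta)+\frac{4\omega^2}n(P,\eta)^2
 =(\eta_1,L^0\eta_1)+c^2\nu\Big(1+\frac{4\omega^2\nu}n\Big) \]
is positive outside $\ker L^0$.

With $R={\sf e}\tilde R$ the equations (\ref{soliton}) become
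\[ -\Delta\tilde R+W_1(\tilde R^2)\tilde R=(\omega-\alpha)^2\tilde R,\qquad
 \alpha={\sf e}^2(-\Delta)^{-1}\big((\omega-\alpha)\tilde R^2\big). \]
For ${\sf e}=0$ they are solved by $(P,0)$, and $L^0$ is invertible on radial
functions. The implicit function theorem gives a nearby radial solution in
$H^2\times C_0$ for small $\sf e$. The operator
$-\Delta+W_1(\tilde R^2)-\Omega^2$ is a small bounded perturbation of its value
at ${\sf e}=0$, where zero is the simple and isolated lowest eigenvalue. So its
zero mode $\tilde R$ is the ground state, and $\tilde R>0$. By elliptic
regularity and $|\omega|<1$, $\tilde R$ is a Schwartz function.

Since $0\le H^{-1}\le(-\Delta)^{-1}$, the nonlocal term of $L$ has norm
$\cO({\sf e}^2)$. Hence $L$ and the operator of the form $\cQ$ are small bounded
perturbations of $L^0$ and of the operator of $\cQ^0$. For these, zero is an
isolated eigenvalue of multiplicity three. Differentiating (\ref{soliton}) shows
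that the three functions $\partial_iR$ remain in both kernels. Thus no further
spectrum reaches zero, and $(S)$ holds. The solution $(-\omega,R,-\alpha)$ has
the same $L$ and $\cQ$ and the opposite charge. \eop

\begin{thebibliography}{99}

\bibitem{AK} W.~Appel, M.K.-H.~Kiessling: Mass and spin renormalization in
Lorentz electrodynamics, {\it Ann. Phys.} {\bf 289}, 24--83 (2001).

\bibitem{Da} C.M.~Dafermos: The second law of thermodynamics and stability,
{\it Arch. Rational Mech. Anal.} {\bf 70}, 167--179 (1979).

\bibitem{Di} P.A.M.~Dirac: Classical theory of radiating electrons,
{\it Proc. Roy. Soc. London A} {\bf 167}, 148--169 (1938).

\bibitem{FGJS} J.~Fr\"ohlich, S.~Gustafson, B.L.G.~Jonsson, I.M.~Sigal: Solitary
wave dynamics in an external potential, {\it Comm. Math. Phys.} {\bf 250},
613--642 (2004).

\bibitem{GHW} S.E.~Gralla, A.I.~Harte, R.M.~Wald: A rigorous derivation of
electromagnetic self-force, {\it Phys. Rev. D} {\bf 80}, 024031 (2009);
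arXiv:0905.2391.

\bibitem{GSS} M.~Grillakis, J.~Shatah, W.~Strauss: Stability theory of solitary
waves in the presence of symmetry I, {\it J. Funct. Anal.} {\bf 74}, 160--197
(1987).

\bibitem{Ha} A.I.~Harte: Electromagnetic self-forces and generalized Killing
fields, {\it Class. Quantum Grav.} {\bf 26}, 155015 (2009).

\bibitem{KOPV} R.~Killip, T.~Oh, O.~Pocovnicu, M.~Vi\c{s}an: Solitons and
scattering for the cubic-quintic nonlinear Schr\"odinger equation on $\R^3$,
{\it Arch. Rational Mech. Anal.} {\bf 225}, 469--548 (2017).

\bibitem{KKS} A.~Komech, M.~Kunze, H.~Spohn: Effective dynamics for a mechanical
particle coupled to a wave field, {\it Comm. Math. Phys.} {\bf 203}, 1--19
(1999).

\bibitem{KS1} M.~Kunze, H.~Spohn: Radiation reaction and center manifolds,
{\it SIAM J. Math. Anal.} {\bf 32}, 30--53 (2000); arXiv:math-ph/9901004.

\bibitem{KS2} M.~Kunze, H.~Spohn: Adiabatic limit for the Maxwell--Lorentz
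equations, {\it Ann. Henri Poincar\'e} {\bf 1}, 625--653 (2000).

\bibitem{LL} L.D.~Landau, E.M.~Lifshitz: {\it The Classical Theory of Fields},
Pergamon Press, Oxford 1962.

\bibitem{LSWW} K.~Lee, J.A.~Stein-Schabes, R.~Watkins, L.M.~Widrow: Gauged $Q$
balls, {\it Phys. Rev. D} {\bf 39}, 1665--1673 (1989).

\bibitem{LR} M.~Lewin, S.~Rota Nodari: The double-power nonlinear Schr\"odinger
equation and its generalizations: uniqueness, non-degeneracy and applications,
{\it Calc. Var. Partial Differential Equations} {\bf 59}, 197 (2020).

\bibitem{Lo} E.~Long: Existence and stability of solitary waves in non-linear
Klein--Gordon--Maxwell equations, {\it Rev. Math. Phys.} {\bf 18}, 747--779
(2006).

\bibitem{LS} E.~Long, D.~Stuart: Effective dynamics for solitons in the nonlinear
Klein--Gordon--Maxwell system and the Lorentz force law, {\it Rev. Math. Phys.}
{\bf 21}, 459--510 (2009); arXiv:0905.0982.

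\bibitem{MMT} Y.~Martel, F.~Merle, T.-P.~Tsai: Stability in $H^1$ of the sum of
$K$ solitary waves for some nonlinear Schr\"odinger equations,
{\it Duke Math. J.} {\bf 133}, 405--466 (2006).

\bibitem{Sp} H.~Spohn: {\it Dynamics of Charged Particles and Their Radiation
Field}, Cambridge University Press 2004; first version arXiv:math-ph/9908024.

\bibitem{St} D.~Stuart: Geodesics and the Einstein nonlinear wave system,
{\it J. Math. Pures Appl.} {\bf 83}, 541--587 (2004).

\end{thebibliography}

\end{document}
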